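\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{defi}[lemm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathcal X}

\begin{document}
\title[Absolutely continuous density of states]{Absolutely continuous density of states for weakly disordered Schr\"odinger operators and lamplighter graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integrated density of states of the one-dimensional Anderson--Bernoulli model is absolutely continuous on the whole real line for every sufficiently small coupling constant. The same is true for any bounded non-constant single-site distribution. The standard Cayley graph of the lamplighter group has purely absolutely continuous spectrum when its switch edges have small weight. There is a finitely generated group with three unweighted Cayley graphs whose spectra are, respectively, purely absolutely continuous, purely singular continuous, and pure point.
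\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Cayley graphs with absolutely continuous spectrum}
Let $G$ be a finitely generated group. A self-adjoint element of $\R[G]$, for instance the adjacency operator of a weighted Cayley graph, acts on $l^2(G)$. By invariance, its spectral type is the type of its spectral measure at $\delta_e$. Grigorchuk and Pittet \cite{GP} show that this measure has no atom when $G$ is amenable and the graph carries a height function. They ask when such a measure is absolutely continuous and when it is singular continuous.

Their main example is the lamplighter group $L=(\Z/2\Z)\wr\Z$, generated by the shift $a$ and the switch $c$. Giving the weight $\lambda>0$ to the switch leads to the operator
\[
A_\lambda=a+a^{-1}+\lambda c .
\]
Its spectral measure is the density of states of a random Schr\"odinger operator (see \cite{GS}, or the proof of Corollary \ref{cor: wreath}). Let us fix the notation. Let $(\omega_n)_{n\in\Z}$ be independent, identically distributed real random variables such that
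\begin{equation}\label{eq: law}
\E\,\omega_0=0,\qquad \E\,\omega_0^2=1,\qquad |\omega_0|\leq M .
\end{equation}
On $l^2(\Z)$ we consider
\[
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda\omega_n\psi_n .
\]
The \emph{density of states} is the probability measure $\mu$ defined by $\int\varphi\,d\mu=\E\langle\varphi(H)\delta_0,\delta_0\rangle$. Its distribution function is the \emph{integrated density of states}. The operator $A_\lambda$ corresponds to the \emph{Anderson--Bernoulli model}, in which $\omega_0=\pm1$ with equal probabilities. For this model, Martinelli and Micheli \cite{MM}, building on \cite{CKM}, proved that $\mu$ is purely singular continuous for all sufficiently large $\lambda$. The following theorem settles the opposite regime.

\begin{theo}\label{theo: main}(Absolute continuity at weak disorder.)
For every $M\geq1$ and every $p\in[1,\infty[$ there exists $\lambda_0>0$ with the following property. If \eqref{eq: law} holds and $0<\lambda<\lambda_0$, then $\mu$ is absolutely continuous on $\R$ and its density belongs to $L^p(\R)$.
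\end{theo}

\begin{rema}
The law of $\omega_0$ may be atomic, $\lambda$ is subject to no arithmetic condition, and no energy is excluded: the band centre, the band edges and the Lifshitz tails are covered. The theorem concerns the averaged measure. The operator $H$ itself has almost surely pure point spectrum \cite{CKM}.
\end{rema}

The proof has two steps, linked by an \emph{escape condition} on transfer matrices (Definition \ref{def: escape}). We record the deduction here and explain the steps in Subsection \ref{sub: ideas}.

\begin{proof}
Let $|E_0|\leq2+M\lambda$. First step: by Theorem \ref{theo: weak disorder}, if $\lambda<\lambda_0(M,p)$ then the escape condition holds at $E_0$ with two exponents $\eta$ and $\eta/p$. Second step: by Theorem \ref{theo: criterion}, this implies that $\mu$ has a density in $L^{1+p}$ on a neighbourhood of $E_0$. Finitely many such neighbourhoods cover the support of $\mu$.
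\end{proof}

\begin{coro}\label{cor: wreath}(Wreath products.)
Let $\mathfrak H$ be a non-trivial group with a finite symmetric generating set $K\not\ni e$. Identify $\mathfrak H$ with the lamp group at the origin in $\mathfrak H\wr\Z$. For all sufficiently small $\lambda>0$, the operator
\[
a+a^{-1}+\lambda\sum_{k\in K}k
\]
on $l^2(\mathfrak H\wr\Z)$ has purely absolutely continuous spectrum. In particular, the spectrum of $A_\lambda$ is purely absolutely continuous for small $\lambda$, whereas it is purely singular continuous for large $\lambda$.
\end{coro}
\begin{proof}
Put $y=\sum_{k\in K}k$. The conjugates $a^nya^{-n}$ commute, and they are independent and identically distributed with respect to the trace. They have mean $0$, variance $|K|$ and norm at most $|K|$. Expand a power of $a+a^{-1}+\lambda y$ and move the powers of $a$ to the right. The trace is a sum over closed walks on $\Z$, and it equals the corresponding moment of the density of states of $H$, with coupling $\lambda\sqrt{|K|}$ and with $\omega_0$ distributed as $y/\sqrt{|K|}$. Hence Theorem \ref{theo: main} applies. The assertion about large $\lambda$ is \cite{MM}.
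\end{proof}

According to \cite[Corollary 1.3]{GP}, a change of generators may turn a pure point spectrum into a continuous one. In fact all three spectral types occur for a single group, without weights.

\begin{coro}\label{cor: three}(One group, three spectral types.)
Let $q\equiv1\pmod4$ be a sufficiently large prime and let $D\subset\Z/q\Z$ be the set of non-zero squares. The adjacency operator of the Cayley graph of $L\times\Z/q\Z$ has
\begin{enumerate}
\item purely absolutely continuous spectrum for the generating set $(\{a^{\pm1}\}\times D)\cup\{(c,0)\}$,
\item purely singular continuous spectrum for the generating set $\{(a^{\pm1},0)\}\cup(\{c\}\times D)$,
\item pure point spectrum for the generating set $\{a^{\pm1},(ac)^{\pm1}\}\times D$.
\end{enumerate}
\end{coro}
\begin{proof}
The three sets are symmetric because $D=-D$. They generate because $D-D$ generates $\Z/q\Z$. For a character $\chi$ of $\Z/q\Z$, the Gauss sum $s=\sum_{x\in D}\chi(x)$ equals $(q-1)/2$ or $(-1\pm\sqrt q)/2$. It is therefore real and large in absolute value. On the $\chi$-isotypic subspace, the three operators are
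\[
s(a+a^{-1})+c,\qquad a+a^{-1}+sc,\qquad s\left(a+a^{-1}+ac+(ac)^{-1}\right).
\]
The sign of the coupling does not affect the Anderson--Bernoulli model, so Corollary \ref{cor: wreath} gives (1) and (2). The third operator has pure point spectrum by the theorem of Grigorchuk and \.Zuk \cite{GZ}.
\end{proof}

\subsection{The integrated density of states at weak disorder}
If $\omega_0$ has a bounded density, then so does $\mu$, by Wegner's estimate \cite{We}; see \cite{ST} for smoothness. These arguments use the regularity of the law of $\omega_0$ and do not apply to a Bernoulli variable. In that case Le Page's theorem gives H\"older continuity of the integrated density of states \cite{LP,CKM}. Bourgain \cite{B1} showed that, away from the centre and the edges of the band, the H\"older exponent tends to $1$ as $\lambda\to0$. Hart and Vir\'ag \cite{HV} made this quantitative. No H\"older exponent smaller than $1$ excludes a singular part.

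The closest earlier result is a later theorem of Bourgain \cite{B2}. He proves that the integrated density of states is $C^k$ on $[-2+\delta,2-\delta]$ when $\lambda$ is a small algebraic number satisfying conditions on its degree, its height and its conjugates. His proof goes through a spectral gap for a subgroup of $SL_2(\R)$ with algebraic entries. His conclusion is stronger than ours, but it concerns countably many couplings and a part of the spectrum. To our knowledge, absolute continuity was not known for any interval of couplings.

\subsection{Moving the energy to gain regularity}\label{sub: ideas}
At each energy $E$, the transfer matrices define a Markov chain on the projective line. The density of $\mu$ is bounded by the squared $L^2$-norm of the stationary density of this chain, in an approximate sense made precise in Proposition \ref{prop: density}. At a fixed energy, the classical tool is the decay of the negative moments $\E|v_n|^{-2s}$ of a vector $v_n$ driven by the transfer matrices. Such decay is possible only for $s<1$, and it places the stationary measure in Sobolev spaces of negative order. It therefore just fails to produce a density.

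We regard $E$ as a second coordinate, which the dynamics leaves fixed. A cotangent vector then has a second component, and we find that it evolves by adding up the squares of a solution of the Schr\"odinger equation. For a cotangent vector to become small, the solution has to decay and, in addition, its $l^2$-mass has to take a prescribed value. The second constraint pushes the critical exponent beyond $1$. The result is an estimate of positive Sobolev order, on average over $E$, and an average over $E$ is all that absolute continuity requires.

Several ideas are borrowed. Averaging over a parameter comes from the theory of Bernoulli convolutions \cite{So,PS}. The use of cotangent directions to obtain Sobolev densities goes back to Tsujii \cite{Ts}; see also \cite{AGT}. Bounding the essential norm of a random composition operator by the mean of a symbol is the method of DeWitt and Dolgopyat \cite{DD}. The scaling limits at the centre and at the edges of the band are classical \cite{KW,DG,FL}. What is new here is the escape condition for the mass, its consequence for $\mu$, and its verification at all energies.

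\subsection{Perspectives and questions}
We obtain $\lambda_0$ by compactness and give no numerical value. In particular, we do not determine the spectral type of the unweighted Cayley graph of $(L,\{a,c\})$. Does the escape condition hold for $A_1$ at some energies? Is the density of $\mu$ continuous for all small $\lambda$? For the Bernoulli law, is $\mu$ absolutely continuous wherever the Lyapunov exponent is less than $\frac12\log2$?

\section{Random Schr\"odinger operators on the line}
Until the end of Section \ref{sec: sobolev}, we only use that the variables $V_n=\lambda\omega_n$ are bounded, independent and identically distributed. Constants in Sections 2--4 may depend on their law.

\subsection{Transfer matrices and angles}
We put
\[
g_n=g_n(E)=\begin{pmatrix}V_n-E&-1\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Since $g_n^{-1}=Jg_nJ$, we have the equality in law
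\begin{equation}\label{eq: inverse}
(g_{n-1}\cdots g_0)^{-1}\overset{\text{law}}{=}J(g_{n-1}\cdots g_0)J ,
\end{equation}
as functions of $E$. We identify the projective line with $\T=\R/\pi\Z$ by means of $e_\theta=(\cos\theta,\sin\theta)$, and we put $d(\theta,\theta')=|\sin(\theta-\theta')|$. A matrix $g\in SL_2(\R)$ acts on $\T$, and
\begin{equation}\label{eq: derivative}
g'(\theta)=|ge_\theta|^{-2},\qquad d(g\theta,g\theta')=\frac{d(\theta,\theta')}{|ge_\theta|\,|ge_{\theta'}|}.
\end{equation}
Let $u_n(E,\cdot)$ be the density of $g_{n-1}\cdots g_0\theta$, where $\theta$ is uniform on $\T$ and independent of the potential. The function $u_n$ is smooth in $(E,\theta)$. Its Fourier coefficients are
\[
\phi_{n,k}(E)=\int_\T e^{2ik\theta}u_n(E,\theta)\,d\theta,\qquad k\in\Z .
\]

\subsection{Fourier coefficients to bound the density of states}
\begin{prop}\label{prop: density}(From angles to energies.)
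There are continuous functions $\rho_n$ on $\R$ such that $\rho_n(E)\,dE$ converges vaguely to $\mu$ and
\[
0\leq\rho_n(E)\leq\frac1{2\pi}\sum_{k\in\Z}|\phi_{n,k}(E)|^2 .
\]
\end{prop}
\begin{proof}
Let $\operatorname{Im}z>0$. Let $m_+(z)$ and $m_-(z)$ be the diagonal entries, at the endpoint, of the resolvents of the restrictions of $H$ to $[1,\infty[$ and to $]-\infty,0]$. They are independent and have the same law. Schur's complement formula gives
\[
(H-z)^{-1}(0,0)+(H-z)^{-1}(1,1)=\frac{m_-+m_+}{1-m_-m_+}=i\,\frac{1-w_-w_+}{1+w_-w_+},
\]
where $w_\pm=(1+im_\pm)/(1-im_\pm)$ lies in the unit disc.

In the coordinate $m=\tan\theta$, the matrix $g_n(z)$ acts by $m\mapsto(V_n-z-m)^{-1}$. Put $m_{+,n}=g_1(z)\cdots g_n(z)\cdot i$, define $m_{-,n}$ in the same way from $V_0,\dots,V_{1-n}$, and let $w_{\pm,n}$ be the corresponding points of the disc. These truncated continued fractions converge to $m_\pm(z)$, because $H$ is bounded. Hence the functions
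\[
G_n(z)=\frac i2\,\E\,\frac{1-w_{-,n}w_{+,n}}{1+w_{-,n}w_{+,n}}=\frac i2\Big(1+2\sum_{k\geq1}(-1)^k\big(\E\,w_{+,n}^k\big)^2\Big),
\]
which are holomorphic with positive imaginary part, converge to $\int(x-z)^{-1}d\mu(x)$. (The convergence is dominated for $\operatorname{Im}z$ large, and extends by Vitali's theorem.) It follows that their representing measures converge vaguely to $\mu$.

For fixed $n$, the modulus $|w_{\pm,n}|$ stays away from $1$ on compact subsets of the closed half-plane. So $G_n$ extends continuously to $\R$, and its representing measure has density $\rho_n=\pi^{-1}\operatorname{Im}G_n$. Finally, for real $E$, a product of transfer matrices acts on $w=e^{2i\theta}$ as an automorphism of the disc. The mean value property gives $\E\,w_{+,n}(E)^k=\phi_{n,k}(E)$ for $k\geq0$, and the bound follows.
\end{proof}

\section{The escape condition}
\subsection{Solutions and their masses}
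Let $\X=(\R^2\setminus\{0\})\times\R$. For a fixed energy $E$ we consider the Markov chain $x_n=(v_n,W_n)$ on $\X$ defined by
\begin{equation}\label{eq: chain}
v_{n+1}=g_nv_n,\qquad W_{n+1}=W_n+\psi_n^2,\qquad\text{where }v_n=(\psi_n,\psi_{n-1}).
\end{equation}
Thus $\psi_{n+1}+\psi_{n-1}=(V_n-E)\psi_n$, and $W_n-W_0$ is the $l^2$-mass of $\psi$ on $[0,n[$. For $0<\eta<1/2$ we put
\[
\Phi(v,W)=|v|^2+\frac{W^2}{|v|^2},\qquad F_\eta(v,W)=|v|^{-2}\,\Phi(v,W)^{-\eta}.
\]

\begin{defi}\label{def: escape}(Escape.)
The \emph{escape condition} holds at $E$ with exponent $\eta$ if there exists $n\geq1$ such that
\[
\E\,F_\eta(x_n)\leq\tfrac1{20}F_\eta(x_0),\qquad\forall x_0\in\X .
\]
\end{defi}

By the Markov property, the inequality then holds for every positive multiple of $n$.

The map $x_0\mapsto x_n$ has the form $\gamma(v,W)=(gv,W+Q(v))$, where $g\in SL_2(\R)$ and $Q$ is a quadratic form. We write $\gamma=(g,Q)$ and $\|\gamma\|=\|g\|+\|Q\|$. Such maps commute with the dilations $(v,W)\mapsto(sv,s^2W)$, so in the ratio $\Phi(\gamma x)/\Phi(x)$ we may assume $|v|=1$. This ratio extends, continuously in $(\gamma,x)$, to the compact space
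\[
\overline\X=\{|v|=1\}\times[-\infty,+\infty],
\]
with the value $|gv|^{-2}$ at $W=\pm\infty$. The ratio and its inverse are bounded by $C\|\gamma\|^C$, for an absolute constant $C$. The same is then true for $F_\eta(\gamma x)/F_\eta(x)$, whose value at $W=\pm\infty$ is $|gv|^{-2+2\eta}$.

\begin{lemm}\label{lem: open}(Escape is an open condition.)
Assume the inequality of Definition \ref{def: escape} holds at $E_0$. Then there is a bounded open interval $I\ni E_0$ such that for all $E\in I$, all $x_0\in\X$ and all $\theta\in\T$,
\begin{gather}
\E\,F_\eta(x_n)\leq\tfrac1{16}F_\eta(x_0),\label{eq: escape}\\
\E\,|(g_{n-1}\cdots g_0)^{\pm1}e_\theta|^{-2+2\eta}\leq\tfrac1{16}.\label{eq: negative}
\end{gather}
\end{lemm}
\begin{proof}
The ratio $\E F_\eta(x_n)/F_\eta(x_0)$ is continuous on $\R\times\overline\X$, and $\overline\X$ is compact. This gives \eqref{eq: escape}. Taking $W_0=\infty$ and using \eqref{eq: inverse} gives \eqref{eq: negative}.
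\end{proof}

\subsection{Choosing coordinates and times}
\begin{lemm}\label{lem: times}(The time may depend on the starting point.)
Let $\widetilde F$ be a continuous function on $\X$ such that $\widetilde F/F_\eta$ is bounded above and below by positive constants. Assume there are $\kappa_0<1$ and positive integers $n_1,\dots,n_m$ such that
\[
\min_i\E\,\widetilde F(x_{n_i})\leq\kappa_0\widetilde F(x_0),\qquad\forall x_0\in\X .
\]
Then the escape condition holds with exponent $\eta$.
\end{lemm}
\begin{proof}
Let $\nu(x)$ be the first $n_i$ which satisfies the inequality for $x_0=x$, and let $N=\max n_i$. Define stopping times by $\tau_0=0$ and $\tau_{j+1}=\tau_j+\nu(x_{\tau_j})$. Then $\kappa_0^{-j}\widetilde F(x_{\tau_j})$ is a supermartingale. Given $n$, stop it at the first $j$ with $\tau_j\geq n$. This $j$ lies between $n/N$ and $n$, and $\tau_j-n<N$. One step of the chain changes $F_\eta$ by a bounded factor, so
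\[
\E F_\eta(x_n)\leq C\,\E\widetilde F(x_{\tau_j})\leq C'\kappa_0^{n/N}F_\eta(x_0).\qedhere
\]
\end{proof}

We shall apply the lemma after changes of coordinates
\begin{equation}\label{eq: change}
(v,W)\mapsto(Pv,\;sW+Q(v)),
\end{equation}
where $P$ is invertible, $s\neq0$ and $Q$ is a quadratic form. This is harmless: $F_\eta$ is comparable to $|v|^{-2+2\eta}(|v|^2+|W|)^{-2\eta}$, so \eqref{eq: change} alters it by a factor bounded above and below.

\section{Sobolev estimates}\label{sec: sobolev}
\begin{theo}\label{theo: criterion}(Escape implies absolute continuity.)
Let $0<\eta'\leq\eta<1/2$. If the escape condition holds at $E_0$ with both exponents $\eta$ and $\eta'$, then $\mu$ has a density in $L^{1+\eta/\eta'}$ on a neighbourhood of $E_0$.
\end{theo}

Throughout this section we fix $n$ and $I$ for which Lemma \ref{lem: open} holds with both exponents. We write $g=g_{n-1}\cdots g_0$ and $f=g^{-1}$, and we view $f=f_E$ as a random diffeomorphism of $\T$. The operator
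\[
\mathcal Lu=\E\,[f'\cdot u\circ f]
\]
acts on functions of $(E,\theta)$, separately for each $E$, and $u_{(j+1)n}=\mathcal Lu_{jn}$. We put $\langle k\rangle=(1+k^2)^{1/2}$ and $\Lambda=(1-\partial_\theta^2)^{1/2}$.

We use the following facts on classical pseudodifferential operators on a closed manifold \cite[Chapter I]{Sh}. Principal symbols multiply under composition. Under conjugation by a diffeomorphism, they transform as functions on the cotangent bundle. An operator of order $0$ is bounded on every Sobolev space, and its norm on $L^2$ modulo compact operators is the supremum of the modulus of its principal symbol. The diffeomorphisms below depend smoothly on $E$ and on $(V_0,\dots,V_{n-1})$, which ranges over a compact set, so all estimates are uniform and we may take expectations.

\subsection{Estimates at each energy}
\begin{lemm}\label{lem: holder}(H\"older dependence on the energy.)
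For $E,E'\in I$, $j\geq0$ and $k\in\Z$,
\[
|\phi_{jn,k}(E)-\phi_{jn,k}(E')|\leq C|k|\,|E-E'|^{1-\eta}.
\]
\end{lemm}
\begin{proof}
Let $\theta_j$ and $\theta_j'$ be the angles after $jn$ steps at the energies $E$ and $E'$, with the same initial angle and the same potential. Put $s=1-\eta$. By \eqref{eq: derivative}, the Cauchy--Schwarz inequality and \eqref{eq: negative},
\[
\E\,d(\theta_{j+1},\theta'_{j+1})^s\leq\tfrac1{16}\E\,d(\theta_j,\theta_j')^s+C|E-E'|^s .
\]
Hence $\E\,d(\theta_j,\theta'_j)^s\leq2C|E-E'|^s$ for all $j$. It remains to note that $|e^{2ik\theta}-e^{2ik\theta'}|\leq2|k|\,d(\theta,\theta')^s$.
\end{proof}

Let $b\in\R$. The operator $u\mapsto(\Lambda^b(u\circ f^{-1}))\circ f$ on $\T$ has principal symbol $(f')^{-b}|k|^b$, where $k$ now denotes the cotangent variable. It follows that
\begin{equation}\label{eq: conjugation}
\Lambda^{-b}\mathcal L\Lambda^{b}=\mathcal M_b+\mathcal R_b\Lambda^{-1},\qquad\mathcal M_bu=\E\,[(f')^{1-b}\,u\circ f],
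\end{equation}
where $\mathcal R_b$ is the expectation of the composition with $f$ followed by an operator of order $0$ on $\T$ depending smoothly on $E$. We also note that for any bounded random operator $T$,
\begin{equation}\label{eq: jensen}
(\E T)(\E T)^*\leq\E[TT^*],
\end{equation}
because $\|\E T^*w\|^2\leq\E\|T^*w\|^2$.

\begin{lemm}\label{lem: pointwise}(A small loss at each energy.)
We have
\[
\sup_{j\geq0}\ \sup_{E\in I}\ \sum_k\langle k\rangle^{-\eta'}|\phi_{jn,k}(E)|^2<\infty .
\]
\end{lemm}
\begin{proof}
Fix $E$ and let $b=\eta'/2$. The operator $Uu=(f')^{1/2}u\circ f$ is unitary on $L^2(\T)$, and $\mathcal M_b=\E[(f')^{1/2-b}U]$. By \eqref{eq: jensen} and \eqref{eq: negative}, $\|\mathcal M_b\|^2\leq\sup\E(f')^{1-\eta'}\leq1/16$. Probability densities are bounded in $H^{-1}(\T)$. Therefore \eqref{eq: conjugation} gives
\[
\|\Lambda^{-b}u_{(j+1)n}\|_{L^2}\leq\tfrac14\|\Lambda^{-b}u_{jn}\|_{L^2}+C.\qedhere
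\]
\end{proof}

\subsection{An estimate on average over the energy}
We identify $I$ with an arc of a circle $\mathbb S$. We extend the matrices to $\mathbb S$ by substituting for $E$ a smooth function on $\mathbb S$ which equals $E$ on $I$. Let $\chi,\chi_1$ be smooth functions of $E$, with values in $[0,1]$ and compact support in $I$, such that $\chi=1$ near $E_0$ and $\chi_1=1$ on the support of $\chi$. We denote by $\|\cdot\|_r$ the norm $\|\mathcal D^r\cdot\|_{L^2}$ of $H^r(\mathbb S\times\T)$, where $\mathcal D=(1-\partial_E^2-\partial_\theta^2)^{1/2}$.

\begin{lemm}\label{lem: symbol}(The escape condition bounds a symbol.)
For $w\in H^\eta(\mathbb S\times\T)$,
\[
\|\chi_1\mathcal M_{\eta/2}w\|_\eta\leq\tfrac12\|w\|_\eta+C\|w\|_{\eta-1}.
\]
\end{lemm}
\begin{proof}
Let $\mathbf f(E,\theta)=(E,f_E(\theta))$ and let $Uw=(f')^{1/2}w\circ\mathbf f$, a unitary operator on $L^2(\mathbb S\times\T)$. Then
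\[
T:=\mathcal D^\eta\chi_1\mathcal M_{\eta/2}\mathcal D^{-\eta}=\E[AU],\qquad A=\mathcal D^\eta\chi_1(f')^{(1-\eta)/2}\,U\mathcal D^{-\eta}U^{-1}.
\]
The operator $A$ is classical of order $0$. Let $\zeta=\xi\,dE+k\,d\theta$ be a non-zero covector at $(E,\theta)$, with $E\in I$. Let $\tilde\zeta=\tilde\xi\,dE+\tilde k\,d\theta$ be the covector at $\mathbf f(E,\theta)$ such that $\mathbf f^*\tilde\zeta=\zeta$. The principal symbol of $AA^*$ at $\zeta$ is
\begin{equation}\label{eq: symbol}
\chi_1^2\,(f')^{1-\eta}\,\big(|\zeta|/|\tilde\zeta|\big)^{2\eta}.
\end{equation}
This expression is continuous and even in $\zeta$, so it suffices to bound its expectation for $k>0$. Put $v=\sqrt k\,e_\theta$. By \eqref{eq: derivative},
\[
\tilde k=k/f'=|fv|^2,\qquad\tilde\xi=\xi-\tilde k\,\partial_Ef_E(\theta)=\xi-\det(fv,\partial_Efv).
\]
For the single factor $g_i^{-1}$ in place of $f$, and $v=(v^1,v^2)$, we have $g_i^{-1}v=(v^2,(V_i-E)v^2-v^1)$, and the determinant equals $-(v^2)^2$. Hence this factor acts on $(Jv,\xi)$ exactly as one step of the chain \eqref{eq: chain}. The action on covectors is compatible with composition. So $(Jfv,\tilde\xi)$ has the law of $x_n$ when $x_0=(Jv,\xi)$.

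Now $|\zeta|^2=|v|^4+\xi^2$ and $F_\eta(v,W)=|v|^{-2+2\eta}(|v|^4+W^2)^{-\eta}$. Therefore the expectation of \eqref{eq: symbol} is $\chi_1^2\,\E F_\eta(x_n)/F_\eta(x_0)$, which is at most $1/16$ by \eqref{eq: escape}.

By \eqref{eq: jensen}, $TT^*\leq\E[AA^*]$. Thus the norm of $T$ modulo compact operators is at most $1/4$. A compact operator $K$ on $L^2$ satisfies $\|Kw\|_0\leq\epsilon\|w\|_0+C_\epsilon\|w\|_{-1}$ for every $\epsilon>0$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop: gain}(A gain on average.)
We have
\[
\sup_{j\geq0}\int\chi(E)^2\sum_k\langle k\rangle^{\eta}|\phi_{jn,k}(E)|^2\,dE<\infty .
\]
\end{prop}
\begin{proof}Put $w_j=\Lambda^{-\eta/2}(\chi u_{jn})$, a smooth function. Multiplication by a function of $E$ commutes with $\mathcal L$ and $\Lambda$, so \eqref{eq: conjugation} gives
\[
w_{j+1}=\chi_1\mathcal M_{\eta/2}w_j+\chi_1\mathcal R_{\eta/2}\Lambda^{-1}w_j .
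\]
The operator $\chi_1\mathcal R_{\eta/2}$ is bounded on $H^0$ and, by differentiation, on $H^1$. By interpolation it is bounded on $H^\eta$. Moreover $\|w\|_{\eta-1}\leq\|\Lambda^{-1}w\|_\eta$, and $\langle k\rangle^{-1}\leq\epsilon+C_\epsilon\langle k\rangle^{-3}$. Hence Lemma \ref{lem: symbol} yields
\[
\|w_{j+1}\|_\eta\leq\tfrac12\|w_j\|_\eta+C\|\Lambda^{-1}w_j\|_\eta\leq\tfrac34\|w_j\|_\eta+C'\|\Lambda^{-3}w_j\|_\eta .
\]
Since $1-\eta>\eta$, Lemma \ref{lem: holder} implies that the norm of $\chi\phi_{jn,k}$ in $H^\eta(\mathbb S)$ is at most $C\langle k\rangle$. Consequently
\[
\|\Lambda^{-3}w_j\|_\eta^2\leq C\sum_k\langle k\rangle^{-6+2\eta}\langle k\rangle^2<\infty,
\]
uniformly in $j$. So $\|w_j\|_\eta$ is bounded. Finally $\|\Lambda^{\eta/2}(\chi u_{jn})\|_0=\|\Lambda^\eta w_j\|_0\leq\|w_j\|_\eta$.
\end{proof}

We can now prove Theorem \ref{theo: criterion}.
\begin{proof}
By Proposition \ref{prop: density}, H\"older's inequality and Lemma \ref{lem: pointwise}, we have on $I$
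\[
\rho_{jn}^{\,1+\eta/\eta'}\leq\Big(\sum_k\langle k\rangle^{-\eta'}|\phi_{jn,k}|^2\Big)^{\eta/\eta'}\sum_k\langle k\rangle^{\eta}|\phi_{jn,k}|^2\leq C\sum_k\langle k\rangle^{\eta}|\phi_{jn,k}|^2 .
\]
By Proposition \ref{prop: gain}, the functions $\rho_{jn}$ are bounded in $L^{1+\eta/\eta'}$ near $E_0$. This space is reflexive, so it contains the vague limit of $\rho_{jn}\,dE$, which is $\mu$.
\end{proof}

\section{Scaling limits}\label{sec: limits}
In this section we are given sequences of couplings $\lambda_j\to0$, of laws satisfying \eqref{eq: law} with a fixed $M$, and of energies $|E_j|\leq2+M\lambda_j$. We usually omit the index $j$. We show that, along a subsequence and in suitable coordinates, the chain \eqref{eq: chain} converges to a diffusion.

\subsection{Diffusion approximation}
\begin{lemm}\label{lem: diffusion}(From chains to flows.)
Let $\ell=\ell_j\to\infty$. Consider recursions $(v_n,W_n)=\gamma_n(v_0,W_0)$ of the form
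\begin{align*}
v_{n+1}&=v_n+\big(\ell^{-1}A_n+\ell^{-1/2}\omega_nB_n+o(\ell^{-1})\big)v_n,\\
W_{n+1}&=W_n+\big(\ell^{-1}q_n+\ell^{-1/2}\omega_nr_n+o(\ell^{-1})\big)(v_n).
\end{align*}
Here the matrices $A_n,B_n$ and the quadratic forms $q_n,r_n$ are deterministic and bounded uniformly in $n$ and $j$, and the remainders are functions of $\omega_n$ which are uniformly $o(\ell^{-1})$. Assume that, for all $0\leq s<t$, the averages over $s\ell\leq n<t\ell$ of $A_n$, $q_n$ and $(B_n,r_n)^{\otimes2}$ converge to $A$, $q$ and a finite sum $\sum_i(B^i,r^i)^{\otimes2}$, independent of $s$ and $t$. If $n/\ell\to T$, then $\gamma_n$ converges in law to the time $T$ map of the It\^o equation
\[
dv=Av\,dt+\sum_iB^iv\,d\beta^i,\qquad dW=q(v)\,dt+\sum_ir^i(v)\,d\beta^i,
\]
where the $\beta^i$ are independent Brownian motions. Every moment of $\|\gamma_n\|$ is bounded uniformly in $j$.
\end{lemm}
\begin{proof}
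This is the standard diffusion approximation \cite[Chapter 11]{SV}; we indicate why the oscillation of the coefficients does no harm. Since $\omega_n$ is bounded and centred, $\E|v_{n+1}|^{2m}\leq(1+C_m/\ell)\E|v_n|^{2m}$. Together with Burkholder's inequality, this bounds all moments and gives $\E\|\gamma_{n'}-\gamma_n\|^4\leq C((n'-n)/\ell)^2$ on bounded time intervals. The interpolated processes are therefore tight.

Expand the increments of a smooth compactly supported function of $\gamma_n$ to second order, and sum the conditional expectations over a window of $\delta\ell$ steps. Replacing $\gamma_n$ by its value at the start of the window costs $O(\delta^{3/2})$ in $L^1$. By the hypothesis on averages, the resulting sum is $\delta$ times the generator of the limit, applied to the function, up to $o(1)$. So every limit point solves the martingale problem of the limit. This problem has a unique solution, because the equation for $v$ is linear and $W$ is an integral along $v$.
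\end{proof}

\subsection{Three regimes}
Put $b=-E$, so that $\psi_{n+1}=(b+\lambda\omega_n)\psi_n-\psi_{n-1}$. Replacing $\psi_n$ by $(-1)^n\psi_n$ changes the signs of $b$ and $\omega_n$, and affects neither $|v_n|$ nor $W_n$. We may thus assume $0\leq b\leq2+M\lambda$. Along a subsequence, $(b-2)\lambda^{-4/3}$ tends to $-\infty$, to a real number, or to $+\infty$. In each case we make a change of coordinates \eqref{eq: change}, and we write $v=(X,Y)$ and $W$ for the new coordinates. Primes denote values after one step.

\medskip\noindent\emph{The elliptic regime: $(b-2)\lambda^{-4/3}\to-\infty$.}
Write $b=2\cos\vartheta$ with $0<\vartheta\leq\pi/2$, and let $\ell=\lambda^{-2}\sin^2\vartheta$. Then $\ell\sin\vartheta\to\infty$. Put $X=\psi_n$ and $Y=(\psi_n\cos\vartheta-\psi_{n-1})/\sin\vartheta$, and divide $W$ by $\ell$. One step reads
\[
v'=R_\vartheta(1+\ell^{-1/2}\omega_nB)v,\qquad W'=W+\ell^{-1}X^2,
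\]
where
\[
R_\vartheta=\begin{pmatrix}\cos\vartheta&\sin\vartheta\\-\sin\vartheta&\cos\vartheta\end{pmatrix},\qquad B=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]

Suppose first that $\ell\sin2\vartheta\to\infty$. We apply Lemma \ref{lem: diffusion} to $R_\vartheta^{-n}v_n$. The coefficients to be averaged are trigonometric polynomials in $n\vartheta$ with frequencies $0,\pm2,\pm4$. So their averages converge to the averages over all rotations.

Otherwise, along a subsequence, $\ell(\vartheta-\pi/2)$ converges. We then apply the lemma to $R_{\pi/2}^{-n}v_n$. The factor $R_{\vartheta-\pi/2}$ contributes a skew-symmetric drift, and the averages are taken over the quarter turns.

In both cases the limit has the form
\begin{equation}\label{eq: elliptic}
dv=Av\,dt+\sum_iB^iv\,d\beta^i,\qquad dW=\tfrac12|v|^2dt,
\end{equation}
where $A$ is skew-symmetric, the flow lies in $SL_2(\R)$, and
\[
\sum_i|B^iv|^2=\tfrac12|v|^2,\qquad\sum_i\det(v,B^iv)^2>0\quad(v\neq0).
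\]
In the first case, the law of the limit is invariant under rotations. In the second case, the frame returns to its initial position every four steps.

\medskip\noindent\emph{The parabolic regime: $(b-2)\lambda^{-4/3}\to\alpha\in\R$.}
Let $\ell=\lambda^{-2/3}$. Put $X=\psi_n$ and $Y=\ell(\psi_n-\psi_{n-1})$, and divide $W$ by $\ell$. Then
\[
Y'=Y+\big(\ell(b-2)+\ell^{-1/2}\omega_n\big)X,\qquad X'=X+\ell^{-1}Y',\qquad W'=W+\ell^{-1}X^2 .
\]
The limit is
\begin{equation}\label{eq: parabolic}
dX=Y\,dt,\qquad dY=\alpha X\,dt+X\,d\beta,\qquad dW=X^2dt .
\end{equation}

\medskip\noindent\emph{The hyperbolic regime: $(b-2)\lambda^{-4/3}\to+\infty$.}
Write $b=2\cosh\kappa$ with $\kappa>0$. Then $\kappa\to0$, because $b\leq2+M\lambda$, and
\[
\sigma:=\frac{\lambda}{2\sqrt\kappa\,\sinh\kappa}\to0 .
\]
Let $\ell=1/\kappa$. Define $X$ and $Y$ by
\[
\psi_n=X+\sigma Y,\qquad\psi_{n-1}=e^\kappa X+\sigma e^{-\kappa}Y .
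\]
A substitution in the recursion gives
\[
X'=e^{-\kappa}(X-\sigma\sqrt\kappa\,\omega_n\psi_n),\qquad Y'=e^\kappa(Y+\sqrt\kappa\,\omega_n\psi_n).
\]
Let $c_\kappa=\kappa/(1-e^{-2\kappa})$, which tends to $1/2$, and replace $W$ by $\sigma^{-1}(\kappa W+c_\kappa X^2)$. The increment of this new coordinate is
\[
\sigma^{-1}\big(\kappa\psi_n^2+c_\kappa(X'^2-X^2)\big)=2\kappa XY-2c_\kappa e^{-2\kappa}\sqrt\kappa\,\omega_nX\psi_n+O(\sigma\kappa|v|^2).
\]
The limit is
\begin{equation}\label{eq: hyperbolic}
dX=-X\,dt,\qquad dY=Y\,dt+X\,d\beta,\qquad dW=2XY\,dt-X^2d\beta .
\end{equation}

\section{Escape at weak disorder}
Let $h$ be a smooth positive function on $\R^2\setminus\{0\}$, homogeneous of degree $-2$, and let $\widetilde F=h\,\Phi^{-\eta}$. We say that a diffusion $x_t=(v_t,W_t)$ as in Lemma \ref{lem: diffusion} \emph{escapes with weight $h$ and exponent $\eta$} if there are $\kappa_0<1$ and positive times $T_1,\dots,T_m$ such that
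\begin{equation}\label{eq: limit escape}
\min_i\ \E\,\widetilde F(x_{T_i})/\widetilde F(x_0)\leq\kappa_0,\qquad\forall x_0\in\overline\X .
\end{equation}
The ratio is continuous on the compact space $\overline\X$. It is therefore enough to find, for each $x_0\in\overline\X$, one time at which it is less than $1$.

\subsection{Diffusions with increasing mass}
\begin{prop}\label{prop: monotone}(An increasing mass forces escape.)
Consider a diffusion as in Lemma \ref{lem: diffusion}, whose flow on $v$ lies in $SL_2(\R)$, with $dW=q(v)\,dt$ and $q\geq0$. Assume that for each $v_0\neq0$:
\begin{enumerate}
\item $h(v_t)$ is a martingale,
\item $\E\,q(v_t)\to\infty$ as $t\to\infty$.
\end{enumerate}
Then the diffusion escapes with weight $h$ and with every sufficiently small exponent $\eta>0$.
\end{prop}
\begin{proof}
Let $\Q_v$ be the law on paths which has density $h(v_T)/h(v)$, up to time $T$, with respect to the law of the diffusion started at $v$. Under these laws $v_t$ is again a Markov process, compatible with dilations. We take $|v_0|=1$ and write $\E_\Q$ for expectation under $\Q=\Q_{v_0}$. Constants below do not depend on $v_0$.

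\emph{Step 1: under $\Q$ the vector decays.}
If $h(v_T)$ is almost surely constant, it equals $h(v_0)$, and then $|v_T|\leq C$. By (2) this fails for large $T$. By the strict form of Jensen's inequality, $\E\sqrt{h(v_T)}<\sqrt{h(v_0)}$ for large $T$. The left-hand side is non-increasing in $T$ and continuous in $v_0$. Compactness and the Markov property then show that it decays exponentially, uniformly in $v_0$. Hence, for some $c>0$,
\begin{equation}\label{eq: decay}
\E_\Q|v_T|\leq C\,\E\sqrt{h(v_T)}\leq Ce^{-cT}.
\end{equation}
The moments of a linear flow grow at most exponentially, so $\E_\Q|v_T|^{-1}\leq Ce^{CT}$. Using Jensen's inequality we obtain
\begin{equation}\label{eq: logs}
\E_\Q\log|v_T|\leq-cT+C,\qquad\E_\Q(\log|v_T|)^2\leq C(1+T)^2 .
\end{equation}

\emph{Step 2: the total mass has no atom.}
Let $S=\int_0^\infty q(v_t)\,dt$. Cutting the integral into unit intervals and using \eqref{eq: decay}, we get $\E_\Q\sqrt S\leq C$. Choose $s_0$ such that $\Q_v(S>s_0)\leq1/2$ for all unit vectors $v$. By (2), for each $v$ there is $T$ such that $\int_0^Tq(v_t)\,dt>s_0$ with positive probability, and hence with positive $\Q_v$-probability. The latter probability is lower semicontinuous in $v$. By compactness, $\inf_{|v|=1}\Q_v(S>s_0)>0$. Considering separately $s>s_0$ and $s\leq s_0$, we find that
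\[
p_*:=\sup_{|v|=1,\ s\in\R}\Q_v(S=s)<1 .
\]
By the Markov property and scaling, the conditional probability of an event $\{S=s\}$, given the path up to time $T$, is at most $p_*$. By L\'evy's zero-one law, it converges to the indicator function of the event. Hence $\Q(S=s)=0$ for every $s$.

\emph{Step 3: the logarithm of $\Phi$ grows on average.}
We claim that for each $x_0\in\overline\X$,
\begin{equation}\label{eq: growth}
\E_\Q\log\big(\Phi(x_T)/\Phi(x_0)\big)\longrightarrow+\infty\qquad(T\to\infty).
\end{equation}
If $W_0=\pm\infty$, the ratio is $|v_T|^{-2}$ and \eqref{eq: logs} applies. Let $W_0$ be finite and let $0<\delta<1$. We have $\Phi(x_T)\geq\delta^2|v_T|^{-2}$ if $|W_T|\geq\delta$, and $\Phi(x_T)\geq|v_T|^2$ always. By \eqref{eq: logs} and the Cauchy--Schwarz inequality,
\[
\E_\Q\log\Phi(x_T)\geq2cT-C+2\log\delta-C(1+T)\,\Q(|W_T|<\delta)^{1/2}.
\]
Now $W_T\to W_0+S$, so $\limsup_T\Q(|W_T|<\delta)\leq\Q(|W_0+S|\leq\delta)$. By Step 2, this tends to $0$ with $\delta$. Taking $\delta$ small proves \eqref{eq: growth}.

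\emph{Step 4: conclusion.}
By \eqref{eq: growth} and compactness, there are $T_1,\dots,T_m$ such that, for each $x_0\in\overline\X$, the expectation in \eqref{eq: growth} exceeds $1$ at some $T_i$. At that time,
\[
\frac{\E\widetilde F(x_{T_i})}{\widetilde F(x_0)}=\E_\Q\Big(\frac{\Phi(x_{T_i})}{\Phi(x_0)}\Big)^{-\eta}\leq1-\eta+O(\eta^2).
\]
The remainder is uniform in $x_0$, because the ratio and its inverse are bounded by $C\|\gamma\|^C$, where $\gamma$ is the flow at time $T_i$.
\end{proof}

\begin{lemm}\label{lem: two}(The elliptic and parabolic limits.)
The diffusions \eqref{eq: elliptic} and \eqref{eq: parabolic} satisfy the hypotheses of Proposition \ref{prop: monotone} for a suitable $h$. In the rotation-invariant case one may take $h=|v|^{-2}$.
\end{lemm}
\begin{proof}
For (1) it is enough to find $h$ annihilated by the generator, since all positive and negative moments of $|v_t|$ are finite.

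Consider \eqref{eq: elliptic}. On functions homogeneous of degree $-2$, the generator acts as an elliptic operator of second order on the unit circle. It has a smooth positive principal eigenfunction $h$. By \eqref{eq: derivative}, the group $SL_2(\R)$ preserves the integral of such functions over the circle, so the eigenvalue is $0$. In the rotation-invariant case, $|v|^{-2}$ is itself a positive eigenfunction. Condition (2) holds because $\E|v_t|^2=e^{t/2}|v_0|^2$.

Consider \eqref{eq: parabolic}, whose generator is $\mathcal A=Y\partial_X+\alpha X\partial_Y+\frac12X^2\partial_Y^2$. We put
\[
h(X,Y)=\int_0^\infty\exp\big(2\alpha X^2s-2Y^2s-2X^3Ys^2-\tfrac23X^6s^3\big)\,ds .
\]
Since $Y^2+Yz+z^2/3\geq c(Y^2+z^2)$, the integral defines a smooth positive function away from the origin. For $X\neq0$, a change of variable gives $h=X^{-2}P(Y/X)$, where
\[
P(x)=\int_x^\infty e^{\varphi(y)-\varphi(x)}\,dy,\qquad\varphi(x)=2\alpha x-\tfrac23x^3 .
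\]
Thus $h$ is homogeneous of degree $-2$. We have $\frac12P'+(\alpha-x^2)P=-\frac12$, and therefore
\[
\mathcal Ah=X^{-2}\big(\tfrac12P'+(\alpha-x^2)P\big)'=0 .
\]

It remains to check (2). By It\^o's formula, $m(t)=\E X_t^2$ satisfies
\[
m'=2\E X_tY_t,\qquad m''=2\E Y_t^2+2\alpha m,\qquad m'''=4\alpha m'+2m .
\]
The polynomial $x^3-4\alpha x-2$ has a positive root. Its two other roots have negative sum and positive product, hence negative real parts. So either $m(t)\to\infty$, or $m$, $m'$ and $m''$ all tend to $0$. In the second case $\E|v_t|^2\to0$, whence $\E h(v_t)\to\infty$ by Jensen's inequality. This contradicts (1).
\end{proof}

\subsection{The hyperbolic limit}
\begin{lemm}\label{lem: gaussian}(A Gaussian computation.)
The diffusion \eqref{eq: hyperbolic} escapes with weight $|v|^{-2}$ and with every exponent $\eta\in\,]0,1/2[$.
\end{lemm}
\begin{proof}
Fix $x_0\in\overline\X$. We show that $\E F_\eta(x_T)/F_\eta(x_0)\to0$. If $X_0=0$, then $|v_T|=e^T$ and $W_T=W_0$, so the ratio is at most $e^{-2(1-\eta)T}$.

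Assume $X_0\neq0$; constants may now depend on $x_0$. Then $X_T=X_0e^{-T}$ and $Y_T=e^TU_T$, where
\[
U_T=Y_0+X_0\int_0^Te^{-2s}\,d\beta_s .
\]
For $T\geq1$ the Gaussian variable $U_T$ has a density bounded by a constant. As $\eta<1/2$,
\begin{equation}\label{eq: gaussian}
\E|v_T|^{-2+2\eta}\leq C\int_\R\big(X_0^2e^{-2T}+e^{2T}u^2\big)^{-1+\eta}du\leq C'e^{-2\eta T}.
\end{equation}
This settles the case $W_0=\pm\infty$. If $W_0$ is finite, integrating \eqref{eq: hyperbolic} gives
\[
W_T=W_0+2TX_0U_T-X_0^2\int_0^T(2s+1)e^{-2s}\,d\beta_s .
\]
The functions $e^{-2s}$ and $(2s+1)e^{-2s}$ are linearly independent on $[0,1]$. So, conditionally on $U_T$, the variable $W_T$ is Gaussian, with variance bounded below for $T\geq1$. Hence $\E\big[|W_T|^{-2\eta}\,\big|\,U_T\big]\leq C$. Since $F_\eta(v,W)\leq|v|^{-2+2\eta}|W|^{-2\eta}$, we conclude by \eqref{eq: gaussian}.
\end{proof}

\subsection{Escape at all energies}
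\begin{theo}\label{theo: weak disorder}(Weak disorder implies escape.)
For every $M\geq1$ and $p\geq1$ there exists $\lambda_0>0$ with the following property. If \eqref{eq: law} holds, $0<\lambda<\lambda_0$ and $|E|\leq2+M\lambda$, then there is $\eta\in\,]0,1/2[$ such that the escape condition holds at $E$ with both exponents $\eta$ and $\eta/p$.
\end{theo}
\begin{proof}
Suppose not. Then there are couplings $\lambda_j\to0$, laws and energies for which the conclusion fails. By Section \ref{sec: limits} we may assume that, in suitable coordinates, the chains converge to one of the diffusions \eqref{eq: elliptic}, \eqref{eq: parabolic}, \eqref{eq: hyperbolic}. By Proposition \ref{prop: monotone} and Lemmas \ref{lem: two} and \ref{lem: gaussian}, this diffusion escapes with some weight $h$ and with every sufficiently small exponent. Fix $\eta$ such that it escapes with the exponents $\eta$ and $\eta/p$.

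Consider either exponent, with the corresponding $\widetilde F$, $\kappa_0$ and $T_i$ from \eqref{eq: limit escape}. Let $n_i=4\lfloor T_i\ell_j/4\rfloor$. The rotating frame of the elliptic regime does not affect $\widetilde F(x_{n_i})$. Indeed, either $\widetilde F$ is invariant under rotations, or the frame is $R_{\pi/2}^{n_i}=1$.

The function $(\gamma,x)\mapsto\widetilde F(\gamma x)/\widetilde F(x)$ is continuous for $x\in\overline\X$ and is bounded by $C\|\gamma\|^C$. By Lemma \ref{lem: diffusion}, it follows that
\[
\E\widetilde F(x_{n_i})/\widetilde F(x_0)\longrightarrow\E\widetilde F(x_{T_i})/\widetilde F(x_0)\qquad(j\to\infty),
\]
uniformly on $\overline\X$. For large $j$ we therefore have
\[
\min_i\E\widetilde F(x_{n_i})\leq\tfrac12(1+\kappa_0)\,\widetilde F(x_0),\qquad\forall x_0\in\X .
\]
Fix such a $j$, large enough for both exponents. In the original coordinates, $\widetilde F$ is comparable to the function in Definition \ref{def: escape}, by the remark following \eqref{eq: change}. Lemma \ref{lem: times} shows that the escape condition holds at $E_j$ with both exponents, a contradiction.
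\end{proof}

\end{document}
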